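\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\BPP}{\mathsf{BPP}}
\newcommand{\ERR}{\mathsf{ERR}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\fair}{fair}
\DeclareMathOperator{\cert}{cert}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\poly}{poly}

\begin{document}
\title{Hardness results for randomized communication complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

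\begin{abstract}
The randomized communication complexity $R(f)$ of a Boolean matrix $f$ is the number of bits that two players with shared coins need in order to compute an entry of $f$ with error $1/3$. It is determined by a linear program over distributions on deterministic protocols, whose size is exponential in the size of $f$. The deterministic analogue of $R(f)$ was recently shown to be $\NP$-hard to compute. For $R(f)$ itself, semidefinite programming gives an estimate that can be off by an exponential. This paper asks whether one can do better.

We show that the exponential loss is unavoidable. For every sufficiently large constant $k$, it is $\NP$-hard to distinguish total Boolean matrices with $R(f)\le k$ from those with $R(f)>2^{k/20}$. This is optimal up to the constant in the exponent. For real-valued matrices, we also prove hardness using the method of Altschuler and Boix-Adser\`a for Multimarginal Optimal Transport, which solves a discrete problem by repeatedly evaluating an exact convex relaxation. For Boolean matrices, we develop a reduction that needs only one evaluation and preserves gaps.
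\end{abstract}

\section{Introduction}

In two-party communication, Alice holds a row $x$ and Bob holds a column $y$ of a known matrix $f$, and they wish to compute $f(x,y)$. If they share random coins, then their strategy is a probability distribution $\mathcal D$ over deterministic protocols $\Pi$. The least worst-case error achievable with $k$ bits is
\begin{equation}\label{eq:err}
\ERR_k(f)=\min_{\mathcal D}\ \max_{x,y}\ \bigl|f(x,y)-\E_{\Pi\sim\mathcal D}\,\Pi(x,y)\bigr|,
\tag{ERR}
\end{equation}
where $\mathcal D$ is supported on protocols that exchange at most $k$ bits. The \emph{randomized communication complexity} $R(f)$ of a Boolean matrix $f$ is the least $k$ with $\ERR_k(f)\le 1/3$.

How hard is it to compute communication complexity from the matrix? Yao raised this question for deterministic protocols in the paper that founded the subject \cite{Yao}, and $\NP$-hardness was established in 2025 \cite{HIL,GHM}. Throughout, ``polynomial time'' means polynomial in the number of entries of $f$, and $f$ is \emph{total}: every entry is specified.

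The randomized question is of a different kind, because \eqref{eq:err} is a linear program. It has few constraints but exponentially many variables, already for $k=2$. Semidefinite programming yields a number between $R(f)$ and $O(4^{R(f)})$ in polynomial time \cite{LS}. To our knowledge, neither a better guarantee nor the $\NP$-hardness of computing $R(f)$ was known. We determine the answer up to the constant in the exponent.

\begin{theorem}[Main result]\label{thm:main}
For every sufficiently large integer $k$, it is $\NP$-hard, under deterministic many-one reductions, to distinguish total Boolean matrices with $R(f)\le k$ from those with $R(f)>2^{k/20}$.
\end{theorem}

In particular, unless $\mathsf P=\NP$, no polynomial-time algorithm approximates $R(f)$ within a constant factor, or even outputs a number between $R(f)$ and $2^{o(R(f))}$.

\subsection{Contributions}

The paper has two parts.
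\begin{enumerate}
\item In \S\ref{sec:red}, we give two reductions from optimizing over a discrete set to computing the distance to its convex hull.
\item In \S\ref{sec:real} and \S\ref{sec:bool}, we apply them to \eqref{eq:err}. In \S\ref{sec:nec}, we recall why the resulting gap is essentially the largest possible.
\end{enumerate}

\subsubsection{Reduction toolkit}

For a nonempty set $S\subseteq\{0,1\}^d$, let $\dist_S(z)$ be the $\ell_\infty$ distance from $z$ to $\conv(S)$. Then $\ERR_k=\dist_S$, where $S$ is the set of matrices computed by deterministic $k$-bit protocols.

Altschuler and Boix-Adser\`a \cite{AB} proved hardness for another linear program over joint distributions, Multimarginal Optimal Transport. Their idea is that the value of the program, as a function of its right-hand side, is an exact convex relaxation of a discrete problem. An algorithm for the value can therefore drive a zeroth-order search that solves the discrete problem. Our first reduction carries this argument over to $\dist_S$.

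The search has two costs. It needs inverse-polynomial accuracy, and it queries points that are not Boolean. Our second reduction, based on the 2-to-1 Games Theorem, avoids both costs. We construct hard instances for which a good query point, the all-ones vector, is known in advance.

\subsubsection{Applications}

\paragraph{Real-valued targets.} Definition \eqref{eq:err} makes sense for any matrix with entries in $[0,1]$. It then measures how well $k$ bits can reproduce prescribed acceptance probabilities. In \S\ref{sec:real}, the first reduction shows that this quantity is hard to compute for every $k\ge2$.

\paragraph{Total Boolean matrices.} In \S\ref{sec:bool}, the second reduction yields Theorem \ref{thm:main}. The input of each player contains $M$ ``cells'', and $f=1$ when one pair of cells encodes a valid certificate. Checking a given cell takes $O(1)$ bits. A good labeling of an underlying game lets the players locate the right cell with $O(\log M)$ bits. If there is no good labeling, they need $\Omega(M)$ bits.

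\begin{remark}[Fixed budgets]
For each large fixed $k$, deciding $R(f)\le k$ is $\NP$-complete. Membership in $\NP$ follows from Carath\'eodory's theorem: guess polynomially many protocols and solve \eqref{eq:err} over them. The deterministic problem is in $\mathsf P$ for every fixed $k$, since a matrix with a deterministic $k$-bit protocol has at most $2^{2^k}$ distinct rows and columns.
\end{remark}

\begin{remark}[Scope]
Theorem \ref{thm:main} concerns public coins and constant $k$. We make no claim about private-coin or quantum protocols.
\end{remark}

\subsection{Related work}

\paragraph{Computing communication complexity.} Kushilevitz and Weinreb \cite{KW} showed that deterministic communication complexity is hard to compute under cryptographic assumptions. Hirahara, Ilango and Loff \cite{HIL}, and independently Gaspers, He and Mackenzie \cite{GHM}, proved $\NP$-hardness. These are the closest results that we know. They concern deterministic protocols, and their proofs are unrelated to ours.

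\paragraph{Hardness of convex hulls.} Passing between membership and optimization is classical \cite{GLS}; the noise-tolerant form that we follow is that of \cite{AB}. Pitowsky \cite{Pit} proved hardness of membership in correlation polytopes, which is closely related to simulating correlations without communication. Our second reduction asks for a distribution over solutions that treats every constraint well. A similar requirement appears in the work of Feige and Kilian on the chromatic number \cite{FK}.

\paragraph{Sources of the ingredients.} The cells are a version of the cheat sheets of \cite{ABK,Anshu}. They are checked by the tensor-product test of \cite{ALMSS}, and their lower-bound analysis follows the entropy argument of \cite{CMS}. The exponential gap between protocols that do and do not use influential coordinates is in the spirit of \cite{CGMS}. Our Fourier calculation resembles that of \cite{GKKRW}, and decoding labels from influences is as in \cite{KKMO}.

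\section{Preliminaries}\label{sec:prelim}

\paragraph{Protocols.} A deterministic $k$-bit protocol is a binary tree of depth at most $k$. Each internal node belongs to one player, who chooses a child as a function of his or her input. Each leaf carries an output bit. The inputs that reach a leaf form a rectangle. Logarithms are in base two unless written $\ln$.

\paragraph{Games.} A \emph{game} $G$ consists of a bipartite multigraph $(U,V,E)$, a label set $[q]$, a relation $\pi_e\subseteq[q]\times[q]$ for each edge, and a probability vector $w$ on $E$. It is \emph{unweighted} if $w$ is uniform. A labeling $\sigma:U\cup V\to[q]$ satisfies $e=(u,v)$ if $(\sigma(u),\sigma(v))\in\pi_e$. We write
\[
\val(G)=\max_\sigma\Pr_{e\sim w}[\sigma\text{ satisfies }e],\qquad
\fair(G)=\max_{\mathcal D}\min_{e\in E}\Pr_{\sigma\sim\mathcal D}[\sigma\text{ satisfies }e],
\]
where $\mathcal D$ ranges over distributions on labelings. In a \emph{matching game}, each $\pi_e$ is a matching, not necessarily perfect.

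\paragraph{The 2-to-1 Games Theorem.} A system of linear equations over $\F_2$ is \emph{regular} if each equation has three distinct variables, each variable lies in exactly five equations, and any two equations share at most one variable.

\begin{theorem}[\cite{KMS1,DKKMS1,DKKMS2,BKS,KMS2}]\label{thm:21}
For all $s<1$ and $\delta>0$, there are integers $t,q$ and a polynomial-time algorithm that maps every sufficiently large regular system $\Phi$ to a game $G$ with $q$ labels and the following properties.
\begin{enumerate}
\item[(a)] In each relation $\pi_e$, every label on either side is related to at most two labels.
\item[(b)] If no assignment satisfies more than an $s$ fraction of $\Phi$, then $\val(G)\le\delta$.
\item[(c)] Each assignment $\xi$ determines a labeling $\sigma_\xi$, and each edge determines a set of at most $t$ equations, such that $\sigma_\xi$ satisfies the edge whenever $\xi$ satisfies those equations.
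\end{enumerate}
\end{theorem}

This is the reduction of \cite{DKKMS1}, whose soundness hypothesis was proved in \cite{KMS2}. It is usually quoted with (c) averaged over the edges, but (c) is what its completeness proof establishes. Each edge is generated from a tuple of equations of bounded length. Labels are linear functions on subspaces, required to respect the equations of the relevant tuples, and $\sigma_\xi$ is obtained by restricting $\xi$ to those subspaces.

\paragraph{Approximately convex minimization.} Suppose that a convex $L$-Lipschitz function on $[0,1]^d$ can be evaluated to additive error $\eta$. Then a randomized algorithm estimates its minimum to additive error $O(d\eta)$, with probability $2/3$, in time $\poly(d,L,1/\eta)$ \cite{BLNR}.

\paragraph{Expanders.} We use two standard families, constructible in polynomial time for every number of vertices $n$ (see \cite{HLW}). First, for each $\delta>0$ there is a constant $D$ and a $D$-regular multigraph in which, for any vertex sets $A,B$ of densities $\alpha,\beta$, at most an $\alpha\beta+\delta\sqrt{\alpha\beta}$ fraction of the ordered adjacent pairs lie in $A\times B$. Second, there is a constant $h_0>0$ and a loopless multigraph of maximum degree four in which at least $h_0|A|$ edges leave each set $A$ with $|A|\le n/2$.

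\paragraph{Hypercontractivity.} For a function $a$ on $\Z_M^n$, let $\hat a(\chi)$ denote its Fourier coefficients under the uniform measure. Let $|\chi|$ be the number of nonzero entries of $\chi\in\Z_M^n$. The General Hypercontractivity Theorem \cite[Chapter 10]{OD} gives $\|T_\rho a\|_2\le\|a\|_{1+1/p}$ for $p>1$ and $0\le\rho\le p^{-1/2}M^{-1/2+1/(p+1)}$, where $T_\rho$ multiplies $\hat a(\chi)$ by $\rho^{|\chi|}$. Hence, if $a$ takes values in $[0,1]$ and has mean $\alpha$, and $\lambda=1/(pM)$, then
\begin{equation}\label{eq:hyper}
\Bigl(\sum_\chi\lambda^{|\chi|}|\hat a(\chi)|^2\Bigr)^{1/2}\le\alpha^{p/(p+1)}\le2\alpha+2^{-p}.
\end{equation}
For the last step, consider separately $\alpha\ge2^{-(p+1)}$ and $\alpha<2^{-(p+1)}$.

\section{Reducing optimization to distance from the hull}\label{sec:red}

The first reduction applies to every set $S$. The second is specific to games, but tolerates constant error.

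\begin{theorem}[Many-query reduction]\label{thm:many}
There are a constant $\kappa>0$ and a randomized algorithm with the following guarantee. Given a nonzero $c\in\Z^d$ and an oracle that evaluates $\dist_S$ on $[0,1]^d$ to error $\kappa/(d\|c\|_1)$, it computes $\max_{z\in S}\langle c,z\rangle$ with probability $2/3$ in time $\poly(d,\|c\|_1)$.
\end{theorem}

\begin{theorem}[One-query reduction]\label{thm:one}
For every $\delta>0$ there are constants $q,\Delta$ such that the following is $\NP$-hard. Given an unweighted matching game $G$ with $q$ labels and maximum degree at most $\Delta$, distinguish $\fair(G)\ge1/3$ from $\val(G)\le\delta$.
\end{theorem}

\subsection{Proof overview}

Both results concern the function
\[
F_c(z)=\|c\|_1\dist_S(z)-\langle c,z\rangle,
\]
which plays the role of the convex envelope in \cite[\S3]{AB}.

\begin{lemma}[The relaxation is exact]\label{lem:exact}
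The function $F_c$ is convex and $2\|c\|_1$-Lipschitz in the $\ell_\infty$ norm. Its minimum over $[0,1]^d$ is $-\max_{z\in S}\langle c,z\rangle$.
\end{lemma}

Theorem \ref{thm:many} searches for this minimum. For Theorem \ref{thm:one}, let $S\subseteq\{0,1\}^E$ record which edges each labeling satisfies, and take $c=w$. Then
\[
\min F_w=-\val(G),\qquad F_w(\mathbf 1)=\dist_S(\mathbf 1)-1=-\fair(G).
\]
So $\fair(G)\le\val(G)$, and the theorem says that the single value $F_w(\mathbf1)$ already separates the two cases.

This is not automatic. A labeling that satisfies most edges may be useless for the remaining ones, and a protocol has to be correct on every input. We therefore arrange that the unsatisfied constraints can be moved around. We do this first for linear equations, and then check that each later step preserves it.

\begin{lemma}[Fair linear equations]\label{lem:lin}
There is a constant $s<1$ such that, for every $\eps>0$, it is $\NP$-hard to distinguish the following two cases for a regular system.
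\begin{itemize}
\item Some distribution over assignments violates each equation with probability at most $\eps$.
\item No assignment satisfies more than an $s$ fraction of the equations.
\end{itemize}
\end{lemma}

The proof is a small modification of H\aa stad's reduction \cite{Has}, and is given in Appendix \ref{app}.

\subsection{Proofs}

\begin{proof}[Proof of Lemma \ref{lem:exact}]
The distance to a convex set is convex and $1$-Lipschitz, which gives the first statement. If $z'\in\conv(S)$ is nearest to $z$, then H\"older's inequality gives $F_c(z)\ge-\langle c,z'\rangle\ge-\max_{z''\in S}\langle c,z''\rangle$. Equality holds when $z$ is a maximizer in $S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:many}]
The oracle evaluates $F_c$ to error $\kappa/d$. By Lemma \ref{lem:exact} and approximately convex minimization, we can estimate $\min F_c$ to error $O(\kappa)$. For small $\kappa$ this error is below $1/2$, and the minimum is an integer.
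\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:one}]
Let $\delta'=\delta/4$. Take $s$ from Lemma \ref{lem:lin}, and take $t$ from Theorem \ref{thm:21} for $s$ and $\delta'$. Apply Lemma \ref{lem:lin} with $\eps=1/(3t)$, take disjoint copies of the system if it is too small, and apply Theorem \ref{thm:21}. In the first case, property (c) and a union bound give $\fair\ge2/3$. In the second case, $\val\le\delta'$. We now modify the game in three steps.

\emph{Matchings.} By property (a), each $\pi_e$ is a bipartite graph of maximum degree two, and so is a union of two matchings $\pi_e^1,\pi_e^2$. Use the labels $[q]\times\{1,2\}$, and relate $(\ell,b)$ to $(r,b)$ when $(\ell,r)\in\pi_e^b$. This is a matching game whose value is no larger than before. Appending one uniformly random $b$ to all labels shows that $\fair\ge1/3$ in the first case.

\emph{Weights.} Replace each edge $e$ by $\lfloor2|E|w_e\rfloor$ unweighted copies. There are at least $|E|$ copies in total, so the value at most doubles.

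\emph{Degrees.} We use the expander replacement of \cite{MR}. Let $v\in V$ have incident edges $e_1,\dots,e_n$, and take a $D$-regular expander on $[n]$ with parameter $\delta'$. Replace $v$ by clones $v_1,\dots,v_n$. For each ordered adjacent pair $(i,i')$, place a copy of $e_i$ between its endpoint in $U$ and $v_{i'}$. The clones have degree $D$, and degrees in $U$ are multiplied by $D$.

Fix a labeling of the new game. Let $\alpha_r$ be the fraction of indices $i$ for which $\pi_{e_i}$ matches the label of the $U$-endpoint of $e_i$ to $r$. Let $\beta_r$ be the fraction of clones labeled $r$. Since the relations are matchings, $\sum_r\alpha_r\le1$. The fraction of satisfied edges at the clones of $v$ is thus at most
\[
\sum_r\bigl(\alpha_r\beta_r+\delta'\sqrt{\alpha_r\beta_r}\bigr)\le\sum_r\alpha_r\beta_r+\delta'.
\]
The last sum is the expected fraction of $e_1,\dots,e_n$ that are satisfied when $v$ takes the label of a random clone. So this operation, applied to all of $V$, raises the value by at most $\delta'$. Applying it next to $U$ leaves all degrees at most $D^2$.

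In the second case the final value is at most $4\delta'=\delta$. The last two steps only copy edges and clone vertices, so they do not decrease $\fair$.
\end{proof}

\section{Application: real-valued targets}\label{sec:real}

We first record what the many-query reduction gives. It covers the small budgets that Theorem \ref{thm:main} does not reach, at the price of allowing real entries.

\begin{prop}[Hardness for every budget]\label{prop:real}
Fix $k\ge2$. Unless $\NP\subseteq\BPP$, no randomized algorithm approximates $\ERR_k(z)$ to additive error $\eps$, for rational matrices $z$ with entries in $[0,1]$, in time polynomial in $1/\eps$ and the size of $z$.
\end{prop}

Let $n=2^{k-1}$. The \emph{index matrix} has rows $x\in[n]$, columns $y\subseteq[n]$, and entry $1$ exactly when $x\in y$.

\begin{lemma}[Forcing the shape of a protocol]\label{lem:shape}
In any deterministic $k$-bit protocol for the index matrix, Alice sends the first $k-1$ bits and Bob then chooses the output.
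\end{lemma}

\begin{proof}
The leaf that contains $(x,\{x\})$ contains no other row. The same holds for $(x,[n]\setminus\{x\})$. This accounts for $2n=2^k$ distinct leaves. So the tree is full, and each row $x$ has exactly two leaves, with column sets $\{y:x\in y\}$ and $\{y:x\notin y\}$.

Consider a node whose strict ancestors all belong to Alice. Every column reaches it, so any row that reaches it has both its leaves below it. If the node is Bob's, he splits the columns into two nonempty parts. This split must be according to whether $x\in y$, for every row $x$ that reaches the node. Hence only one row does, and the node has depth $k-1$. Conversely, if the node has depth $k-1$, its two leaves belong to one row and have different outputs, so the node is Bob's.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:real}]
By Theorem \ref{thm:many}, it suffices to show that maximizing $\langle c,\Pi\rangle$ over deterministic $k$-bit protocols is $\NP$-hard for polynomially bounded integer $c$. We reduce from \textsc{Max-$n$-Cut} on a graph with edge set $E$.

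Let $c$ be block diagonal. The first block has entry $|E|+1$ where the index matrix is $1$, and $-(|E|+1)$ where it is $0$. The second block is the vertex-edge incidence matrix of the graph, with one $+1$ and one $-1$ in each column. The second block contributes at most $|E|$ and can always be made to contribute $0$. So an optimal protocol computes the index matrix on the first block.

By Lemma \ref{lem:shape}, Alice then partitions the vertices into $n$ classes, and Bob outputs a function of the class and his edge. Any partition and any such function are possible. The best contribution of an edge is $1$ if its endpoints lie in different classes, and $0$ otherwise. The optimum is therefore a known number plus the size of a maximum $n$-cut.
\end{proof}

\section{Application: total Boolean matrices}\label{sec:bool}

We now prove Theorem \ref{thm:main}. Fix an integer $K\ge1$ and set
\[
p=K+10,\qquad M=10^4p,\qquad\lambda=\frac1{pM},\qquad m=\Bigl(\frac{400}{\lambda}\Bigr)^2.
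\]
We also need the following much smaller numbers, which depend only on $K$:
\[
\theta=\frac{2^{-p}}{10},\qquad\tau=\frac{\theta^4\lambda^{2p}}p,\qquad\tau'=\frac{\theta^2\tau}p,\qquad\delta=\frac{\theta\tau\tau'}{p^2}.
\]
Let $G$ be a game from Theorem \ref{thm:one} for this $\delta$. We construct a total Boolean matrix $f$ in polynomial time and prove the following two bounds.

\begin{prop}[Completeness]\label{prop:yes}
If $\fair(G)\ge1/3$, then $R(f)\le18\log p+C$, where $C$ is an absolute constant.
\end{prop}

\begin{prop}[Soundness]\label{prop:no}
If $\val(G)\le\delta$, then $R(f)>K$.
\end{prop}

Theorem \ref{thm:main} follows by taking $K=\lceil2^{k/20}\rceil$. The essential point is that the first bound does not depend on $q$ or $\Delta$.

\subsection{The matrix}

Let $X=\Z_M^{q\times m}$ and $Y=[m]^q\times\Z_M^q$, and write $y\in Y$ as $y=(i,s)$. For an edge $e$ and an \emph{address} $j\in\Z_M$, call $(x,y)\in X\times Y$ \emph{$j$-consistent on $e$} if
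\begin{equation}\label{eq:cons}
x_{\ell,i_r}+s_r=j\qquad\text{for all }(\ell,r)\in\pi_e.
\end{equation}
Thus any one matched pair of labels reveals the address. For $P=(u,x)\in U\times X$ and $Q=(v,y)\in V\times Y$, write $P\sim_jQ$ if $(x,y)$ is $j$-consistent on some edge between $u$ and $v$.

The relation $\sim_j$ may be expensive to check. The next lemma makes it cheap, provided that the players hold additive shares of a certificate.

\begin{lemma}[Certificates]\label{lem:cert}
There are an integer $N\ge M$ with $N=O_K(\log(|V|+1))$, and strings $\cert_j(P,Q)\in\F_2^N$ computable in polynomial time for all $P\sim_jQ$, with the following property. Suppose that Alice holds $(P,g)$, Bob holds $(Q,h)$, and both know $j$, where $g,h\in\F_2^N$. Call their input \emph{$j$-valid} if
\[
P\sim_jQ\quad\text{and}\quad g+h=\cert_j(P,Q).
\]
There is a public-coin test in which Alice sends $44$ bits, after which Bob always accepts a $j$-valid input and accepts any other input with probability at most $1/20$.
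\end{lemma}

\begin{proof}
Give each $Q$ a distinct nonzero name in $\F_2^b$, where $b=\lceil\log(|V||Y|+1)\rceil$. Each $P$ is related by $\sim_j$ to at most $d=\Delta|Y|$ values of $Q$. List their names, and pad the list with zero vectors to obtain $L_j(P)\in(\F_2^b)^d$.

Parse $g+h$ as a pair $(z,Z)$. Here $z=(\eta,\omega_1,\dots,\omega_d)$ with $\eta\in\F_2^d$ and $\omega_t\in\F_2^b$, and $Z$ is a matrix with $d$ rows, each of the same length as $z$. So $N=(d+1)d(b+1)\ge M$. Write row $t$ of $Z$ as $(Z'_{t,1},\dots,Z'_{t,d},Z''_{t,1},\dots,Z''_{t,d})$, following the format of $z$. Consider the conditions
\begin{enumerate}
\item[(i)] $Z=\eta z^{\mathsf T}$;
\item[(ii)] $\sum_t\eta_t=1$, and $Z'_{t,t'}=0$ for $t\ne t'$;
\item[(iii)] $(\omega_1,\dots,\omega_d)=L_j(P)$;
\item[(iv)] $\sum_tZ''_{t,t}$ is the name of $Q$.
\end{enumerate}
Conditions (i) and (ii) force $\eta$ to be a unit vector, with its $1$ in some position $t$. Then (iii) and (iv) say that $Q$ is entry $t$ of the list. So the conditions have no solution unless $P\sim_jQ$, and exactly one solution in that case. We define $\cert_j(P,Q)$ to be this solution.

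Conditions (ii)--(iv) are linear in $g+h$. Together they assert that a vector known to Alice equals a vector known to Bob, and one random parity detects a failure with probability $1/2$. For (i), the players draw public random vectors $\rho,\rho'$. Alice sends her shares of $\rho^{\mathsf T}Z\rho'$, $\langle\rho,\eta\rangle$ and $\langle\rho',z\rangle$. Bob adds his shares and checks that the first bit is the product of the other two. If $Z\ne\eta z^{\mathsf T}$, this check fails with probability at least $1/4$. One trial uses four bits, and eleven trials give error $(3/4)^{11}<1/20$.
\end{proof}

The rows of $f$ are the pairs $(P,(g_j)_{j\in\Z_M})$ and its columns are the pairs $(Q,(h_j)_{j\in\Z_M})$, with \emph{cells} $g_j,h_j\in\F_2^N$. Define
\[
f=1\quad\Longleftrightarrow\quad\bigl((P,g_j),(Q,h_j)\bigr)\text{ is $j$-valid for some }j\in\Z_M.
\]
This matrix is total. It has $|U||X|2^{MN}$ rows and $|V||Y|2^{MN}$ columns, so for fixed $K$ it can be written down in polynomial time.

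\subsection{Locating the cell}

\begin{proof}[Proof of Proposition \ref{prop:yes}]
The players use their public coins to draw a labeling $\sigma$ from a distribution that attains $\fair(G)$. Bob sends $(i_r,s_r)$ for $r=\sigma(v)$. Alice replies with $j=x_{\sigma(u),i_r}+s_r$ and her $44$ bits for testing cell $j$. They do this three times independently, and Bob announces $1$ if some test accepts.

If $f=0$, then no cell is valid, and the error is at most $3/20$. If $f=1$, then some cell $j^*$ is valid, so $(x,y)$ is $j^*$-consistent on an edge $e$ between $u$ and $v$. Each labeling satisfies $e$ with probability at least $1/3$, and then $j=j^*$ by \eqref{eq:cons}. The error is at most $(2/3)^3<1/3$.

The cost is $3(\lceil\log m\rceil+2\lceil\log M\rceil+44)+1$. Since $m=O(p^4)$ and $M=O(p)$, this is $18\log p+O(1)$.
\end{proof}

\subsection{Hiding the address}

Let $\nu_j$ be the distribution of $(P,Q)$ obtained by choosing a uniform edge $e=(u,v)$ and then a uniform pair $(x,y)$ that is $j$-consistent on $e$. Let $\nu$ be defined in the same way, but with $x$ and $y$ independent and uniform. We write $\nu(a,b)=\E_\nu[a(P)b(Q)]$, and similarly for $\nu_j$.

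The next lemma says that, when the game has small value, no rectangle of non-negligible measure learns much about the address. The first error term is multiplicative. This is what permits a lower bound exponentially larger than the cost of the protocol above.

\begin{lemma}[Mixing]\label{lem:mix}
Suppose that $\val(G)\le\delta$. For all $a:U\times X\to[0,1]$, $b:V\times Y\to[0,1]$ and $j\in\Z_M$,
\[
|\nu_j(a,b)-\nu(a,b)|\le\frac{\nu(a,b)}{100}+2^{-p}.
\]
\end{lemma}

\begin{proof}
Write $a_u=a(u,\cdot)$ and $b_{v,i}=b(v,i,\cdot)$. These are functions on $\Z_M^{q\times m}$ and $\Z_M^q$, respectively. Define the low-degree influences
\[
\Inf_\ell(u)=\sum_{|\psi|\le p,\ \psi_{\ell,\cdot}\ne0}|\hat a_u(\psi)|^2,\qquad
\Inf_r(v)=\E_i\sum_{|\chi|\le p,\ \chi_r\ne0}|\hat b_{v,i}(\chi)|^2,
\]
where $i$ is uniform in $[m]^q$. By Parseval's identity, the influences at each vertex sum to at most $p$.

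\emph{Exceptional edges.} Call $e=(u,v)$ exceptional if some $(\ell,r)\in\pi_e$ has $\Inf_\ell(u)\ge\tau$ and $\Inf_r(v)\ge\tau'$. At most $p/\tau$ labels of $u$ and $p/\tau'$ labels of $v$ meet these thresholds. Give each vertex a random such label, if it has one. Each exceptional edge is then satisfied with probability at least $\tau\tau'/p^2$. So the fraction of exceptional edges is at most $\delta p^2/(\tau\tau')=\theta$, and they contribute at most $\theta$ to the difference in the lemma.

\emph{Fourier expansion.} Fix any other edge $e=(u,v)$. Let $\alpha$ be the mean of $a_u$, let $\beta_i$ be the mean of $b_{v,i}$, and let $\beta=\E_i\beta_i$. Below, $\chi$ ranges over the vectors in $\Z_M^q$ that vanish at every label $r$ unmatched by $\pi_e$. Let $\chi^i\in\Z_M^{q\times m}$ have entry $\chi_r$ at position $(\ell,i_r)$ for each $(\ell,r)\in\pi_e$, and zeros elsewhere. Note that $|\chi^i|=|\chi|$.

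A uniform $j$-consistent pair is obtained by drawing $x$, $i$ and the unmatched $s_r$ uniformly, and solving \eqref{eq:cons} for the remaining $s_r$. With $\zeta=e^{2\pi\sqrt{-1}/M}$, orthogonality of characters gives
\[
\E[a(u,x)b(v,y)]=\E_i\sum_\chi\zeta^{\,j\sum_r\chi_r}\,\hat a_u(\chi^i)\,\hat b_{v,i}(\chi).
\]
The term $\chi=0$ equals $\alpha\beta$, which is the contribution of $e$ to $\nu(a,b)$. It remains to bound
\begin{equation}\label{eq:sum}
\E_i\sum_{\chi\ne0}|\hat a_u(\chi^i)|\,|\hat b_{v,i}(\chi)|.
\end{equation}
We use the following fact twice:
\begin{equation}\label{eq:hit}
\text{each fixed }\psi\text{ is of the form }\chi^i\text{ with probability at most }m^{-|\psi|}\text{ over }i.
\end{equation}
Indeed, $\psi=\chi^i$ determines $\chi$, and also determines $i_r$ wherever $\chi_r\ne0$. Let $H$ be the set of labels $r$ that $\pi_e$ matches to some $\ell$ with $\Inf_\ell(u)\ge\tau$. We split \eqref{eq:sum} into three parts.

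\emph{Terms with $|\chi|>p$.} By Cauchy--Schwarz, Parseval and \eqref{eq:hit}, these contribute at most $m^{-p/2}\le\theta$.

\emph{Terms with $|\chi|\le p$ whose support meets $H$.} We have $|H|\le p/\tau$. Since $e$ is not exceptional, $\Inf_r(v)<\tau'$ for all $r\in H$. By Cauchy--Schwarz and Parseval, these terms contribute at most
\[
\Bigl(\sum_{r\in H}\Inf_r(v)\Bigr)^{1/2}\le(p\tau'/\tau)^{1/2}=\theta.
\]

\emph{The remaining terms.} Summing over the remaining $\chi$ only, put
\[
A(i)=\sum_\chi\lambda^{-|\chi|}|\hat a_u(\chi^i)|^2,\qquad B(i)=\sum_\chi\lambda^{|\chi|}|\hat b_{v,i}(\chi)|^2.
\]
These terms contribute at most $\E_i\sqrt{A(i)B(i)}$. Parseval and \eqref{eq:hyper} give $\sqrt{B(i)}\le\min(1,2\beta_i+2^{-p})$. Since $\lambda^2m=400^2$, \eqref{eq:hit} and \eqref{eq:hyper} give
\[
\E A\le\sum_{\psi\ne0}(\lambda m)^{-|\psi|}|\hat a_u(\psi)|^2\le\frac1{400^2}\sum_\psi\lambda^{|\psi|}|\hat a_u(\psi)|^2\le\Bigl(\frac{2\alpha+2^{-p}}{400}\Bigr)^2.
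\]
Moreover, $A$ is concentrated. It depends only on the coordinates $i_r$ for which $r\notin H$ is matched to some $\ell$. Changing such a coordinate affects only the terms with $\chi_r\ne0$, and their sum always lies in $[0,\lambda^{-p}\Inf_\ell(u)]$, where $\Inf_\ell(u)<\tau$. The Efron--Stein inequality yields
\[
\Var A\le\lambda^{-2p}\,\tau\sum_\ell\Inf_\ell(u)\le\lambda^{-2p}\tau p=\theta^4.
\]
Using $\sqrt A\le\sqrt{\E A}+\sqrt{|A-\E A|}$, we conclude that
\[
\E\sqrt{AB}\le\frac{(2\alpha+2^{-p})(2\beta+2^{-p})}{400}+(\Var A)^{1/4}\le\frac{\alpha\beta}{100}+\frac{2^{-p}}{80}+\theta.
\]

Averaging over the edges, the difference in the lemma is at most $\nu(a,b)/100+2^{-p}/80+4\theta$. This is at most the claimed bound.
\end{proof}

\subsection{The lower bound}

We compare two distributions on the entries of $f$.
\begin{itemize}
\item Under $\mu_0$, draw $(P,Q)$ from $\nu$, and draw all cells independently and uniformly.
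\item Under $\mu_1$, draw a uniform address $j$ and draw $(P,Q)$ from $\nu_j$. Draw the cells uniformly subject to $g_j+h_j=\cert_j(P,Q)$.
\end{itemize}
Under $\mu_1$ we always have $f=1$. Under $\mu_0$ we have $f=1$ with probability at most $M2^{-N}\le1/100$.

\begin{lemma}[Corruption]\label{lem:corr}
If $\val(G)\le\delta$, then every rectangle $\mathcal R$ satisfies
\[
\mu_1(\mathcal R)\ge0.9\,\mu_0(\mathcal R)-10\cdot2^{-p}.
\]
\end{lemma}

\begin{proof}
For each $P$, consider the tuples $(g_j)_j$ for which $(P,(g_j)_j)$ is a row of $\mathcal R$. Let $a(P)$ be their density among all tuples. Let $\varphi_j^P$ be the density of $g_j$, relative to the uniform distribution, when one of these tuples is chosen uniformly. Let $t_j(P)$ be the total variation distance of $\varphi_j^P$ from uniform. If $a(P)=0$, take $\varphi_j^P=1$. Define $b(Q)$, $\varphi_j^Q$ and $t'_j(Q)$ in the same way for columns. Then $\mu_0(\mathcal R)=\nu(a,b)$.

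The relative entropies of the marginals $\varphi_j^P$ sum to at most $\ln(1/a(P))$. If $a(P)\ge2^{-p}$, Pinsker's inequality therefore gives $\E_j\,t_j(P)\le\sqrt{p/(2M)}\le1/100$. So for every $P$,
\begin{equation}\label{eq:pinsker}
\E_j\bigl[a(P)t_j(P)\bigr]\le\frac{a(P)}{100}+2^{-p},
\end{equation}
and likewise for $b$ and $t'_j$.

Two densities $\varphi,\varphi'$ at total variation distance $\gamma$ satisfy
\[
\E[\varphi\varphi']\ge\bigl(\E\sqrt{\varphi\varphi'}\bigr)^2\ge\bigl(\E\min(\varphi,\varphi')\bigr)^2\ge1-2\gamma.
\]
Translating a density does not change its distance from uniform. So, conditionally on $(j,P,Q)$, the probability of $\mathcal R$ under $\mu_1$ is
\[
a(P)b(Q)\,\E_g\bigl[\varphi_j^P(g)\,\varphi_j^Q(g+\cert_j(P,Q))\bigr]\ge a(P)b(Q)\bigl(1-2t_j(P)-2t'_j(Q)\bigr).
\]
It follows that
\[
\mu_1(\mathcal R)\ge\E_j\bigl[\nu_j(a,b)-2\nu_j(at_j,b)-2\nu_j(a,bt'_j)\bigr].
\]
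Lemma \ref{lem:mix} gives $\nu_j(a,b)\ge0.99\,\nu(a,b)-2^{-p}$. Applying it to the pair $(at_j,b)$, and then using \eqref{eq:pinsker}, gives
\[
\E_j\,\nu_j(at_j,b)\le1.01\Bigl(\frac{\nu(a,b)}{100}+2^{-p}\Bigr)+2^{-p}.
\]
The same bound holds for $(a,bt'_j)$. Altogether, $\mu_1(\mathcal R)\ge0.94\,\nu(a,b)-9.04\cdot2^{-p}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:no}]
Suppose that $R(f)\le K$. For each outcome of the coins, the inputs with output $0$ form a disjoint union of at most $2^K$ rectangles. Sum Lemma \ref{lem:corr} over these rectangles and average over the coins. Since $p=K+10$, we obtain
\[
\Pr_{\mu_1}[\text{output }0]\ge0.9\Pr_{\mu_0}[\text{output }0]-0.01\ge0.9\cdot\tfrac23\cdot0.99-0.01>\tfrac13.
\]
This is a contradiction, because $f=1$ on the support of $\mu_1$.
\end{proof}

\section{Necessity of an exponential limit on the gap}\label{sec:nec}

Unless $\mathsf P=\NP$, the bound $2^{k/20}$ in Theorem \ref{thm:main} cannot be raised to a large constant multiple of $4^k$. This follows from the known relation between communication and margins (see \cite{LS}), whose short proof we include.

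\begin{prop}[Exponential approximation]
A polynomial-time algorithm computes a number between $R(f)$ and $O(4^{R(f)})$.
\end{prop}

\begin{proof}
Let $\gamma$ be the largest number for which there are vectors $a_x,b_y$ of norm at most one with $(2f(x,y)-1)\langle a_x,b_y\rangle\ge\gamma$ for all $x,y$.

Given a $k$-bit protocol with error $1/3$, take vectors indexed by the coins and the leaves, weighted by the distribution of the coins. Let $b_y$ be the indicator that $y$ is a column of the leaf. Let $a_x$ be the corresponding row indicator, multiplied by $+1$ or $-1$ according to whether the leaf outputs $1$ or $0$. These vectors have squared norm at most $2^k$, and $\langle a_x,b_y\rangle=2\E\Pi(x,y)-1$. Hence $\gamma\ge2^{-R(f)}/3$.

Conversely, extend the vectors to unit length using new orthogonal directions. The signs of their inner products with a public Gaussian vector agree with probability $\frac12+\frac1\pi\arcsin\langle a_x,b_y\rangle$. A majority vote over $O(\gamma^{-2})$ trials then shows that $R(f)=O(\gamma^{-2})$.

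Finally, $\gamma$ is the value of a semidefinite program. It is at least inverse-polynomial in the size of $f$, since Alice can always send her row. So it can be estimated within a factor of two in polynomial time. Output a suitable constant multiple of the estimate of $\gamma^{-2}$.
\end{proof}

\appendix
\section{Proof of Lemma \ref{lem:lin}}\label{app}

We may assume that $\eps<1/2$. We first construct a system with three variable occurrences per equation, and then make it regular.

\paragraph{Spreading the violations.} For every $\eta>0$ there is a $q$ for which the following is $\NP$-hard \cite{ALMSS,Raz}: given a game with $q$ labels in which each $\pi_e$ is the graph of a map $[q]\to[q]$, distinguish value $1$ from value at most $\eta$. Take $\eta=2\eps/25$. Choose $T$ so that $qe^{-\eps T/6}\le1/10$. Replace the labels by $\Lambda=[q]\times[T]$, and extend the maps by $\pi_e(\ell,t)=(\pi_e(\ell),t)$. The value does not change.

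Now apply H\aa stad's test. Each vertex $u$ has a table $A_u:\F_2^\Lambda\to\F_2$, folded so that $A_u(y+\mathbf1)=A_u(y)+1$. The free table entries are the variables. Draw an edge $e=(u,v)$ from $w$, uniform vectors $x,y\in\F_2^\Lambda$, and a vector $z\in\F_2^\Lambda$ whose bits are independently $1$ with probability $\eps/2$. Form the equation
\[
A_v(x)+A_u(y)+A_u(y+x\circ\pi_e+z)=0.
\]
We make one change: discard the equation if, for some $\ell$, more than $\eps T$ of the bits $z_{\ell,1},\dots,z_{\ell,T}$ equal $1$. By the Chernoff bound, the discarded weight is at most $1/10$.

Suppose that a labeling $\sigma$ satisfies every edge of the original game. Choose a uniform $t\in[T]$, and set $A_u(y)=y_{\sigma(u),t}$ at every vertex $u$. The left side of the equation becomes $z_{\sigma(u),t}$. So every retained equation is violated with probability at most $\eps$.

Suppose instead that the value is at most $\eta$. Fix any tables, and let $(1+\gamma)/2$ be the weight that they satisfy before discarding. Let $\hat A_u$ denote the Fourier coefficients of $(-1)^{A_u}$. For $S\subseteq\Lambda$, let $S_e$ be the set of labels with an odd number of $\pi_e$-preimages in $S$. Expanding the test gives
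\[
\gamma=\E_e\sum_S\hat A_u(S)^2\,\hat A_v(S_e)\,(1-\eps)^{|S|}.
\]
By folding, only sets of odd size have nonzero coefficients. Label each vertex by drawing a set according to its squared coefficients, and then a uniform element of that set. The expected satisfied weight is at least
\[
\E_e\sum_{S\neq\emptyset}\frac{\hat A_u(S)^2\hat A_v(S_e)^2}{|S|}\ge2\eps\,\E_e\sum_S\hat A_u(S)^2\hat A_v(S_e)^2(1-\eps)^{2|S|}\ge2\eps\gamma^2,
\]
where the last step is Cauchy--Schwarz. Hence $\gamma\le1/5$, and the violated retained equations have weight at least $0.4-0.1=0.3$.

If $n_0$ equations are retained, replace each one of weight $\omega$ by $\lfloor10n_0\omega\rfloor$ copies. There are at most $10n_0$ copies, and in the second case at least $2n_0$ are violated. We thus have an unweighted system, with $n$ equations say, in which every assignment violates at least $n/5$ equations in the second case.

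\paragraph{Bounding occurrences.} Consider the nine points and twelve lines of the affine plane over $\F_3$. Give each point a variable over $\F_2$, and require each line to sum to zero. Adding the four lines through a point shows that its variable equals the sum of all nine variables. So the variables are all equal, and hence all zero. Call this system a \emph{zero gadget}.

Following \cite{PY}, give each of the $3n$ occurrences its own variable. Join the occurrences of each old variable by an expander of maximum degree four. For each expander edge $\{y,y'\}$, introduce a fresh variable $t$ and two fresh zero gadgets, with distinguished variables $z$ and $z'$. Add the equations
\[
y+t+z=0,\qquad y'+t+z'=0.
\]
The $26$ equations attached to the edge can be satisfied simultaneously if and only if $y=y'$.

The new system has at most $157n$ equations. Each has three distinct variables, any two share at most one variable, and each variable lies in between one and five equations. Every old assignment extends to one that satisfies all the added equations, so the first case is preserved.

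In the second case, take any assignment and give each old variable the majority value of its occurrences. Suppose that $n'$ occurrences disagree with their majority. Then at least $n/5-n'$ of the original equations are violated. By expansion, at least $h_0n'$ of the added equations are violated as well. So a fraction of the equations bounded below by an absolute constant is violated.

\paragraph{Exactly five occurrences.} Take three disjoint copies of the system, and set all right-hand sides in the third copy to zero. For each variable $y$ with fewer than five occurrences, add the equation $y^{(1)}+y^{(2)}+y^{(3)}=0$ on its three copies. Two equations still share at most one variable, and each deficient variable gains one occurrence. The assignment $(\xi,\xi,0)$ violates only copies of equations that $\xi$ violates, so the first case is preserved. The number of equations grows by a factor of at most six, and the first copy is intact, so the second case is preserved with a smaller absolute constant. After four rounds the system is regular. \qed

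\end{document}
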